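\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{Stable blowup for the NLS with normal dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the non-elliptic Schr\"odinger equation $iu_t+\Delta_xu-u_{zz}+|u|^{p-1}u=0$ on $\R^d_x\times\R_z$, $d\in\{1,2\}$, has an open set of regular, finite-mass data that blow up in finite time, provided $p$ is slightly larger than $1+\frac4d$. The collapse is self-similar in $x$ and is wider in $z$ by a factor of order $|\log(T-t)|^{1/2}$.
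\end{abstract}

\maketitle

\begin{center}
\begin{minipage}{100mm}
{\small {\bf Key Words:} Hyperbolic Schr\"odinger equation; normal dispersion; stable blowup; self-similar solutions.}\\
{\small {\bf AMS Classification:} 35Q55, 35B44, 35B35.}
\end{minipage}
\end{center}

\section{Introduction}

This paper concerns singularity formation for a nonlinear Schr\"odinger equation whose dispersion has opposite signs in different directions:
\begin{equation}\label{HNLS}
i\partial_tu+\Delta_xu-\partial_z^2u+F(u)=0,\qquad F(u):=|u|^{p-1}u,\qquad u(0)=u_0 .
\end{equation}
The spatial variable is $X=(x,z)\in\R^d\times\R=\R^n$, with $n=d+1\in\{2,3\}$. Equation \eqref{HNLS} is called the hyperbolic, or non-elliptic, NLS. Its cubic version models deep-water wave trains when $n=2$ and optical pulses in a normally dispersive medium when $n=3$; see \cite{SW,SS}.

The local theory is the same as for the elliptic equation \cite{GS93}. In particular, for $p\geq 3$, data in $H^2(\R^n)$ give rise to a unique maximal solution $u\in C([0,T);H^2)$. It conserves the mass $\|u\|_{L^2}^2$ and the energy
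$$
\int_{\R^n}\tfrac12|\nabla_xu|^2-\tfrac12|\partial_zu|^2-\tfrac1{p+1}|u|^{p+1}\,dX .
$$
The equation is invariant under translations, phase rotations, the Lorentz group $SO(d,1)$ acting on $X$, and the scaling $u\mapsto\lambda^\alpha u(\lambda^2t,\lambda X)$, where $\alpha:=\frac2{p-1}$.

Whether a regular, localized solution of a non-elliptic NLS can blow up is a long-standing question; see \cite{GS93,SW,SS}. The energy is indefinite, so it yields neither a priori bounds nor a virial proof of blowup. There are no localized travelling waves to serve as blowup profiles \cite{GS96}, and the standing and self-similar waves of \cite{KNZ} have infinite mass. For the cubic equation on $\R^3$, asymptotic and numerical studies indicate that even weak normal dispersion splits a focusing pulse and arrests its collapse \cite{FMP,LNM}. For the cubic equation on $\R^2$, the conjecture recorded in \cite{DMPS} is that all solutions scatter. We know of no published proof of blowup for \eqref{HNLS} from $H^2$ data, for any power.

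We prove that blowup occurs and, more importantly, that it can be \emph{stable}. Thus normal dispersion does not in general prevent collapse, even for generic data.

To state the result, we first consider solutions that do not depend on $z$. These have infinite mass and solve the focusing equation
\begin{equation}\label{NLS}
i\partial_tU+\Delta U+F(U)=0\quad\text{on }\R\times\R^d,
\end{equation}
whose critical regularity is $s_c:=\frac d2-\alpha$. Given $b>0$, put $\Lambda:=\alpha+y\cdot\nabla$ and $\cD:=i+b\Lambda$. Then
\begin{equation}\label{U}
U(t,x):=(-2bt)^{-\frac\alpha2-\frac i{2b}}\,Q\bigl(\tfrac x{\sqrt{-2bt}}\bigr),\qquad t<0,
\end{equation}
solves \eqref{NLS} exactly when
\begin{equation}\label{Qeq}
\cD Q=i\Delta Q+iF(Q).
\end{equation}
The stability of $U$ is governed by the real-linear operator $\cL:=i\Delta+iF'(Q)-\cD$. Stable blowup at the self-similar rate for \eqref{NLS} with small $s_c>0$ was discovered by Merle, Rapha\"el, and Szeftel \cite{MRS10}. The profile was constructed by Bahri, Martel, and Rapha\"el \cite{BMR}, and its mode stability was proved by Li \cite{Li0,Li1,Li2}:

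\begin{theorem}[\cite{BMR,Li0,Li1,Li2}]\label{T:Li}
Let $d\in\{1,2\}$ and let $s_c>0$ be sufficiently small. There exist $b>0$, with $b\to0$ and $s_c\sim b^{-1}e^{-\pi/b}$ as $s_c\to0$, and a smooth, radial, nowhere vanishing solution $Q$ of \eqref{Qeq} with the following property. For all sufficiently small $\delta>0$, the spectrum of $\cL$ on $\dot H^{s_c+\delta}(\R^d)$ meets the closed right half-plane only in the isolated eigenvalues $0$, $b$, and $2b$. Their algebraic multiplicities are $1$, $d$, and $1$.
\end{theorem}

The spectral assertion combines \cite[Proposition~4.5]{Li0}, \cite[Theorem~1.1]{Li1}, and \cite[Theorem~1.2]{Li2}, where $\cL$ appears as $i\mathcal H_b$. The last of these rests on the spectral property of Merle and Rapha\"el, whose verification uses numerics. We take Theorem~\ref{T:Li}, together with the bounds on $Q$ quoted in Lemma~\ref{L:Q}, as given. Our own arguments involve no numerics.

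Our blowup profile is the following function of $Y=(y,Z)\in\R^d\times\R$:
\begin{equation}\label{Phi}
\Phi(Y):=U\bigl(-\tfrac{1+Z^2}{2b},y\bigr)=\jp Z^{-\alpha-\frac ib}\,Q\bigl(\tfrac y{\jp Z}\bigr).
\end{equation}
Data will be taken in the Banach space $S^{M,k}$ of $C^k$ functions on $\R^n$ with norm $\max_{j\leq k}\|\jp X^{M+j}\nabla^jf\|_{L^\infty}$. It contains the Schwartz class and embeds in $H^k$ when $M>\frac n2$. Let $R$ denote the positive radial ground state of $\Delta R-R+R^{1+4/d}=0$ on $\R^d$.

\begin{theorem}[Stable blowup]\label{T:main}
Let $d\in\{1,2\}$ and let $p>1+\frac4d$ be sufficiently close to $1+\frac4d$. There is a constant $\kappa=\kappa(d,p)>0$, satisfying
\begin{equation}\label{kappa}
b^3\kappa\longrightarrow 2\|R\|_{L^2}^2\big/\|yR\|_{L^2}^2\quad\text{as }p\downarrow1+\tfrac4d,
\end{equation}
for which the following holds. For every $M>\frac n2$ there exist an integer $k$ and an open set $\mathcal O\subset S^{M,k}$, containing $C^\infty$ functions, such that the solution $u\in C([0,T);H^k)$ of \eqref{HNLS} with any $u_0\in\mathcal O$ blows up at a finite time $T$.

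More precisely, set
$$
\lambda_*(t):=\sqrt{2b(T-t)}\quad\text{and}\quad\mu_*(t):=\sqrt{2\kappa(T-t)|\log(T-t)|}.
$$
There exist $X_*\in\R^n$, $g_*\in SO(d,1)$, and a real function $\gamma(t)$ such that
\begin{equation}\label{conv}
\lambda_*^\alpha e^{-i\gamma}\,u\bigl(t,X_*+g_*(\lambda_*y,\mu_*Z)\bigr)\longrightarrow\Phi(y,Z)\quad\text{uniformly on $\R^n$ as }t\to T .
\end{equation}
The solution stays bounded outside every neighborhood of $X_*$, and as $t\to T$,
\begin{equation}\label{rate}
\|\nabla u(t)\|_{L^2}^2\sim(T-t)^{s_c-\frac12}|\log(T-t)|^{\frac12}.
\end{equation}
\end{theorem}

The theorem covers powers slightly above cubic on $\R^3$ and slightly above quintic on $\R^2$. It says nothing about the exactly cubic equation on $\R^3$; note that $\kappa\to\infty$ in that limit. Openness is proved in $S^{M,k}$, not in the energy space.

The mechanism is as follows. If the term $\partial_z^2u$ is dropped from \eqref{HNLS}, the slices $z=\text{const}$ decouple, and $U(t-\frac{h^2z^2}{2b},x)$ is a solution for every $h>0$. It is self-similar with profile $\Phi$, and $h$ is the ratio of its width in $x$ to its width in $z$. The dropped term has relative size $h^2$ at all scales, so it is not made negligible by the collapse. Everything therefore depends on which way it drives $h$. In the rescaled time $s\approx\frac1{2b}|\log(T-t)|$, we will find
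\begin{equation}\label{law}
h_s=-\kappa h^3+O(h^4).
\end{equation}
Since $\kappa>0$, normal dispersion flattens the singularity and thereby weakens its own effect. For the elliptic equation the same computation gives the opposite sign.

The constant $\kappa$ is defined through an eigenfunction of $\cL^*$ that is not explicit. We determine its sign in Section~\ref{S:kappa} by a compactness argument as $b\to0$. The value \eqref{kappa} agrees with what one obtains from the formal modulation equations of \cite{FMP}.

In Section~\ref{S:lin} we linearize the decoupled equation about $\Phi$. Expanding eigenfunctions in powers of $Z$ and applying Theorem~\ref{T:Li}, we find exactly $2d+4$ modes that do not decay. One of them changes $h$. The others correspond to symmetries of \eqref{HNLS}, including the Lorentz boosts, which tilt the collapsing filament.

The nonlinear analysis is in Section~\ref{S:proof}. The term $h^2\partial_Z^2$ is small but costs two derivatives. We recover them by an energy estimate at high regularity, where this term is skew-adjoint and rescaling provides strong damping. Coupling such an estimate to a semigroup bound at lower regularity is a scheme used by Merle, Rapha\"el, Rodnianski, and Szeftel \cite{MRRS}. As $F$ is not smooth at the origin, we must also keep the solution from vanishing. Here we follow Cazenave and Naumkin \cite{CN} and use weights that weaken as the number of derivatives grows.

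Logarithmic corrections produced by a neutral mode are classical for the semilinear heat equation \cite{BK,MZ}; see \cite{HNW} for a treatment by dynamic rescaling. The closest precedent for our result is the work of Merle, Rapha\"el, and Szeftel \cite{MRS20}. They lift a self-similar solution of the supercritical heat equation to one more dimension, with finite-codimensional stability, and the ansatz \eqref{Phi} is the analogue of theirs. A related construction for Burgers' equation with transverse viscosity appears in \cite{CGM}. In those problems the added direction is dissipative.

\section{Preliminaries}\label{S:prelim}

We write $\jp Y:=(1+|Y|^2)^{1/2}$ and $(f_1,f_2):=\Re\int f_1\bar f_2$. The notation $A\sim B$ means $A\lesssim B\lesssim A$. Function spaces are regarded as real vector spaces, and spectra refer to their complexifications. Differential operators are given their maximal domains. We write $F^{(q)}$ for the $q$-th real derivative of $F$. Thus $|F^{(q)}(\phi)|\lesssim_q|\phi|^{p-q}$ for $\phi\neq0$, and $F'(\phi)$ has norm $p|\phi|^{p-1}$. On functions of $Y\in\R^n$ we understand $\Lambda=\alpha+Y\cdot\nabla$ and $\cD=i+b\Lambda$.

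In Lemma~\ref{L:Q} and Section~\ref{S:kappa}, implicit constants are independent of $b$. Elsewhere $p$ is fixed, and constants may depend on it and on $M$.

The next lemma is a weakened form of the asymptotics from \cite{BMR,Li1} collected in \cite[\S2.2]{Li2}.

\begin{lemma}[Bounds on the profile]\label{L:Q}
The function $Q$ of Theorem~\ref{T:Li} satisfies $\inf\jp y^\alpha|Q|>0$ and
\begin{equation}\label{Qbound}
|\nabla^jQ(y)|\lesssim_je^{-2|y|/3}+e^{-1/b}\jp y^{-\alpha-j}\quad\text{for all }j\geq0 .
\end{equation}
Moreover, $P:=e^{ib|y|^2/4}Q$ satisfies
\begin{equation}\label{Pbound}
|\Re P-R|\lesssim b^{1/3}e^{-|y|}\quad\text{and}\quad|\Im P|\lesssim e^{-1/b}\quad\text{for }|y|\leq b^{-1/3}.
\end{equation}
\end{lemma}

At $t=-\frac1{2b}$ we have $U=Q$, while $\partial_tU$ and $\partial_t^2U$ are equal to
\begin{equation}\label{Q12}
Q_1:=\cD Q=i\Delta Q+iF(Q),\qquad Q_2:=(\cD+2b)Q_1=i\Delta Q_1+iF'(Q)Q_1 .
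\end{equation}
Both lie in $H^\infty(\R^d)$. Note that $\cL Q_1=2bQ_1$ and $Q_1(0)\neq0$.

\begin{lemma}\label{L:Phi}
We have $|\Phi|\sim\jp Y^{-\alpha}$ and $|\nabla^j\Phi|\lesssim_j\jp Y^{-\alpha-j}$. Furthermore,
\begin{equation}\label{Phieq}
\cD\Phi=(\partial_tU)\bigl(-\tfrac{1+Z^2}{2b},y\bigr)=i\Delta_y\Phi+iF(\Phi).
\end{equation}
\end{lemma}

\begin{proof}
Put $r=|t|^{1/2}+|x|$. Lemma~\ref{L:Q} gives $|U|\sim r^{-\alpha}$ and $|\nabla^jU|\lesssim r^{-\alpha-j}$. By \eqref{NLS} and induction, $|\partial_t^l\nabla^jU|\lesssim r^{-\alpha-2l-j}$. The bounds on $\Phi$ now follow from the chain rule. Identity \eqref{Phieq} follows from \eqref{NLS} and the homogeneity relation $(\alpha+\frac ib+x\cdot\nabla+2t\partial_t)U=0$.
\end{proof}

We now fix parameters. Given $M>\frac n2$, choose integers $m$, $\ell$, and $k$ with
\begin{equation}\label{param}
m\geq6,\qquad(m-3)b\geq p\|\Phi\|_{L^\infty}^{p-1},\qquad\ell\geq2M+10,\qquad k:=m+2\ell+4 .
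\end{equation}
Next choose $0<\delta<\min\{\frac1{2k+10},M-\frac n2\}$ small enough for Theorem~\ref{T:Li}, and set
$$
\sigma:=\tfrac n2-\alpha+\delta=\tfrac12+s_c+\delta\in(\tfrac12,1).
$$
The linear theory takes place in the Hilbert space
$$
\cH:=\dot H^\sigma\cap\dot H^m(\R^n)\subset L^\infty(\R^n).
$$

The energy estimate uses weighted norms depending on a parameter $0\leq\rho\leq1$. Let $\chi:=\jp{\rho Y}^{\alpha-M}$ and
$$
w_j:=\begin{cases}\jp Y^{\min\{j,5\}-\sigma}\chi^{-1},&0\leq j\leq k-\ell,\\ (w_{k-\ell})^{(k-j)/\ell},&k-\ell<j\leq k,\end{cases}
\qquad\|f\|_\rho^2:=\sum_{j=0}^k\|w_j\nabla^jf\|_{L^2}^2 .
$$
These norms increase with $\rho$. For $\rho>0$ they all define the same space $\Sigma$, which is invariant under affine changes of variables and satisfies $S^{M,k}\hookrightarrow\Sigma\hookrightarrow H^k$.

The estimates that follow are uniform in $\rho$. From the definitions, $w_k=1$ and
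\begin{equation}\label{weights}
|\nabla w_j|\lesssim\jp Y^{-1}w_j,\qquad\jp Y^{-\frac12}w_j\leq w_{j+1}\leq\jp Yw_j\qquad(j<k).
\end{equation}
Since $\jp Y^{-n-\delta}$ is integrable,
\begin{equation}\label{symbol}
|\nabla^jf|\leq\jp Y^{\frac\delta2-\alpha-j}\chi\ \text{ for all }j\leq k\quad\Longrightarrow\quad\|f\|_\rho\lesssim1 .
\end{equation}
Finally, for $r>0$ and $j\geq1$,
\begin{equation}\label{chi}
1-\chi^r\lesssim_r\min\{1,\rho\jp Y\},\qquad|\nabla^j\chi^r|\lesssim_{r,j}\min\{1,\rho\jp Y\}\jp Y^{-j}\chi^r .
\end{equation}
In particular, $\|\chi\Phi\|_\rho\lesssim1$ and $\|(1-\chi)\Phi\|_0\lesssim\rho^{\delta/2}$.

\begin{lemma}[Embeddings]\label{L:emb}
We have
\begin{gather}
|\nabla^jf|\lesssim\|f\|_\rho\,\jp Y^{\delta-\alpha-\min\{j,2\}}\chi\quad\text{for }j\leq\tfrac k2,\label{ptwise}\\
\|f\|_\cH+\|\nabla f\|_\cH+\|Y\otimes\nabla f\|_\cH+\|\nabla^2f\|_\cH\lesssim\|f\|_0 .\label{weak}
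\end{gather}
\end{lemma}

\begin{proof}
For $j\leq3$, \eqref{ptwise} is the embedding $H^2\subset L^\infty$, rescaled to dyadic annuli. For $4\leq j\leq\frac k2\leq k-\ell-2$, the same embedding on unit balls gives the bound $\|f\|_\rho\jp Y^{\sigma-4}\chi$. This suffices because $4-\frac n2\geq2$.

Decomposing $f$ into dyadic annuli and using real interpolation between $L^2$ and $\dot H^1$, we get
$$
\|f\|_{\dot H^\sigma}\lesssim\|\jp Y^{-\sigma}f\|_{L^2}+\|\jp Y^{1-\sigma}\nabla f\|_{L^2}.
$$
Since $m+2\leq k-\ell$, this yields \eqref{weak}.
\end{proof}

We call $\phi$ \emph{admissible} on $\Omega\subset\R^n$ if $\jp Y^{-\alpha-\delta}\chi\lesssim|\phi|\lesssim\jp Y^{-\alpha+\delta}\chi$ there. Constants in the next lemma depend on the constants in this condition.

\begin{lemma}[Nonlinear estimates]\label{L:nl}
Let $\phi$ be admissible on $\Omega$, let $1\leq q\leq k+2$, and let $j_1+\dots+j_q=j\leq k$. Then
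\begin{equation}\label{multi}
\Bigl\|\jp Yw_j\,|F^{(q)}(\phi)|\prod_{l=1}^q|\nabla^{j_l}f_l|\Bigr\|_{L^2(\Omega)}\lesssim\prod_{l=1}^q\|f_l\|_\rho .
\end{equation}
If $v=\chi\Phi+\eps$ is admissible on $\R^n$ and $\|\eps\|_\rho\leq1$, then
\begin{equation}\label{quad}
\|F(v)-F(\chi\Phi)-F'(\chi\Phi)\eps\|_\rho\lesssim\|\eps\|_\rho^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $j_1$ be the largest index, and apply \eqref{ptwise} to the other factors. As $\alpha(p-1)=2$ and $(|p-q|+q-1)\delta\leq1$, the function in \eqref{multi} is at most a constant times
$$
w_j\jp Y^{-\beta}|\nabla^{j_1}f_1|\prod_{l\geq2}\|f_l\|_\rho,\qquad\beta:=\sum_{l\geq2}\min\{j_l,2\}.
$$
It remains to see that $w_j\jp Y^{-\beta}\leq w_{j_1}$. If $j_l\leq2$ for all $l\geq2$, then $\beta=j-j_1$ and we use \eqref{weights}. Otherwise $\beta\geq2$ and $j_1\geq3$, and then $w_j\leq\jp Y^2w_{j_1}$. This proves \eqref{multi}.

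For \eqref{quad}, let $\Omega:=\{|\eps|<\frac12|\chi\Phi|\}$. On this open set, the functions $\chi\Phi+\theta\eps$ with $0\leq\theta\leq1$ are admissible, and the expression to be estimated equals
$$
\int_0^1(1-\theta)F''(\chi\Phi+\theta\eps)[\eps,\eps]\,d\theta .
$$
The chain rule and \eqref{multi} bound its contribution by $C\|\eps\|_\rho^2$.

Outside $\Omega$, \eqref{ptwise} forces $\|\eps\|_\rho\jp Y^\delta\gtrsim1$, and so $\jp Y^{-1}\lesssim\|\eps\|_\rho^2$. There we apply \eqref{multi} to each of the three terms separately, writing $F(\phi)=\frac1pF'(\phi)\phi$ when $j=0$. The spare factor $\jp Y$ supplies the required smallness.
\end{proof}

\subsection{Local well-posedness}
The following is a variant of the local theory in \cite{CN}.

\begin{proposition}\label{P:lwp}
Suppose $\|u_0\|_1\leq A$ and $|u_0|\geq A^{-1}\jp X^{-M-\delta}$. There is $T_0=T_0(A)>0$ such that \eqref{HNLS} has a solution $u\in C([0,T_0];\Sigma)$ with
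$$
|u-u_0|\leq\tfrac12|u_0|\quad\text{and}\quad|\partial_tu|\lesssim_A\jp X^{-M-1}.
$$
\end{proposition}

\begin{proof}
By \eqref{weights} and integration by parts, Schwartz solutions of the free equation obey $|\partial_t\|u\|_1^2|\lesssim\|u\|_1^2$. Hence the free propagator is a strongly continuous group on $\Sigma$.

Consider the closed convex set of those $u\in C([0,T_0];\Sigma)$ with $\|u(t)\|_1\leq2A$ and $|u-u_0|\leq\frac12|u_0|$. Its elements are admissible with $\rho=1$. By \eqref{multi}, $F$ is bounded and Lipschitz on this set in the norm of $\Sigma$. For small $T_0$, the Duhamel map $u\mapsto\tilde u$ therefore contracts distances and satisfies $\|\tilde u(t)\|_1\leq2A$. Moreover, by \eqref{ptwise},
$$
|\partial_t\tilde u|\lesssim|\nabla^2\tilde u|+|u|^p\lesssim_A\jp X^{-M-1}.
$$
Thus $|\tilde u-u_0|\leq\frac12|u_0|$ for small $T_0$, and the map has a fixed point.
\end{proof}

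\section{The flattening constant}\label{S:kappa}

In this section we define $\kappa$ and prove that it is positive. All functions here live on $\R^d$.

\begin{proposition}\label{P:kappa}
For small $s_c>0$ there exists $\Xi\in L^2(\R^d)$ such that
\begin{equation}\label{Xi}
(\Xi,(\cL-2b)f)=0\quad\text{whenever }f,\cL f\in L^2,
\end{equation}
and $(\Xi,Q_1)\neq0$. The number
\begin{equation}\label{kdef}
\kappa:=-\frac{(\Xi,iQ_2)}{b\,(\Xi,Q_1)}
\end{equation}
satisfies \eqref{kappa}. In particular, $\kappa>0$ for small $s_c$.
\end{proposition}

\begin{proof}
We first construct $\Xi$, then identify its limit as $b\to0$, and finally evaluate the two pairings. We use the conjugated operator
\begin{equation}\label{K}
\cK:=e^{ib|y|^2/4}\cL e^{-ib|y|^2/4}=i\bigl(\Delta-1+\tfrac{b^2}4|y|^2\bigr)+bs_c+iF'(P).
\end{equation}

\textbf{Step 1:} Construction of $\Xi$.

The first term on the right of \eqref{K} is skew-adjoint on $L^2$, with core $C_c^\infty$. The last term is relatively compact, by local elliptic regularity and the decay of $Q$. As $s_c\neq2$, the operator $\cL-2b$ is Fredholm of index zero on radial $L^2$ functions. Its kernel contains $Q_1$. Hence there is a radial $\Xi\neq0$ in $L^2$ with $\cL^*\Xi=2b\Xi$, which is \eqref{Xi}.

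Normalize $\|e^{-|y|/4}\Xi\|_{L^2}=1$. Pairing the equation with $\Xi$, and using \eqref{Qbound} and $p>3$, we get
$$
(2-s_c)b\|\Xi\|_{L^2}^2\lesssim\int|Q|^{p-1}|\Xi|^2\lesssim1+e^{-1/b}\|\Xi\|_{L^2}^2 .
$$
Therefore
\begin{equation}\label{XiL2}
\|\Xi\|_{L^2}\lesssim b^{-1/2}.
\end{equation}

\textbf{Step 2:} The limit of $\Theta:=e^{ib|y|^2/4}\Xi$.

Let $\varphi(y)=\varphi_0(b^{1/3}y)$, where $\varphi_0$ is a smooth radial cutoff supported in the unit ball and equal to $1$ for $|y|\leq\frac12$. Since $\cK^*\Theta=2b\Theta$,
$$
|(1-\Delta)\Theta|\lesssim(b+e^{-|y|})|\Theta|\quad\text{for }|y|\leq b^{-1/3}.
$$
With $w=\varphi e^{-|y|/4}$, the normalization and \eqref{XiL2} give
$$
(w^2\Theta,(1-\Delta)\Theta)=\|\nabla(w\Theta)\|_{L^2}^2+\int(w^2-|\nabla w|^2)|\Theta|^2\geq\tfrac{15}{16}-o(1).
$$
It follows that $\int e^{-|y|}|\Theta|^2\gtrsim1$. As $\int e^{-|y|/2}|\Theta|^2=1$, the $L^2$ norm of $\Theta$ on some fixed ball is bounded below.

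By elliptic regularity, every sequence $b\to0$ therefore has a subsequence along which $\Theta\to\Theta_0\neq0$ in $L^2_{\rm loc}$. The limit is radial, lies in $e^{|y|/4}L^2$, and by \eqref{Pbound} satisfies
$$
L_-\Re\Theta_0=0\quad\text{and}\quad L_+\Im\Theta_0=0,
$$
where $L_-:=1-\Delta-R^{4/d}$ and $L_+:=1-\Delta-(1+\frac4d)R^{4/d}$. In particular $(1-\Delta)\Theta_0\in L^2$. Since $1-\Delta$ is injective on $e^{|y|/4}L^2$, we deduce $\Theta_0\in H^2$.

On radial functions, $L_+$ is invertible and $\ker L_-$ is spanned by $R$; see \cite{Kwong,Weinstein}. Thus $\Theta_0=cR$ for some real $c\neq0$. It suffices to prove the proposition along such subsequences.

\textbf{Step 3:} Evaluation of the pairings.

Write $[f]:=(\Xi,\varphi f)$. If $|f|\lesssim e^{-|y|/2}$ on the support of $\varphi$, then $[f]=O(1)$. If in addition $f\in H^2_{\rm loc}$ and $\nabla f$ obeys the same bound, then applying \eqref{Xi} to $\varphi f$ gives
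\begin{equation}\label{br}
[\cL f]=2b[f]+O(b^{10}),
\end{equation}
because the commutator is supported where $|y|\geq\frac12b^{-1/3}$. From \eqref{Qeq} we compute
$$
\cL(iQ)=0\quad\text{and}\quad\cL(i|y|^2Q)=-4\Lambda Q-4s_cQ-2b\,i|y|^2Q .
$$
As $s_c$ is exponentially small, \eqref{br} yields
\begin{equation}\label{br1}
[iQ]=O(b^9)\quad\text{and}\quad[\Lambda Q]=-b\,[i|y|^2Q]+O(b^{10}).
\end{equation}

To evaluate $[i|y|^2Q]$, let $\mathbf 1_b$ be the indicator of $\{|y|\leq b^{-1/3}\}$, and let $G_b\in H^2$ be the real radial solution of
$$
\bigl(1-\Delta-p\mathbf 1_b|P|^{p-1}\bigr)G_b=\mathbf 1_b|y|^2\Re P .
$$
By \eqref{Pbound} and the invertibility of $L_+$, it exists for small $b$ and converges in $H^2$ to $G:=L_+^{-1}(|y|^2R)$. The equation then gives $(1-\Delta)G_b=O(e^{-3|y|/5})$, whence $|G_b|+|\nabla G_b|\lesssim e^{-3|y|/5}$. By \eqref{K} and \eqref{Pbound},
$$
\cK G_b=-i|y|^2P+O(b^2e^{-|y|/2})\quad\text{for }|y|\leq b^{-1/3}.
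$$
The identity $L_+(\frac d2R+y\cdot\nabla R)=-2R$ shows that $(R,G)=\frac12\|yR\|_{L^2}^2$. Thus \eqref{br} with $f=e^{-ib|y|^2/4}G_b$, together with Step~2, gives
\begin{equation}\label{br2}
-[i|y|^2Q]=2b(\Theta,\varphi G_b)+O(b^2)=b\bigl(c\|yR\|_{L^2}^2+o(1)\bigr).
\end{equation}

By \eqref{Qbound}, \eqref{Q12}, and \eqref{XiL2}, inserting $\varphi$ changes the pairings in \eqref{kdef} by $O(b^{10})$. Now
$$
Q_1=iQ+b\Lambda Q\quad\text{and}\quad iQ_2=-iQ-2b\Lambda Q-2bQ+ib^2(\Lambda^2+2\Lambda)Q .
$$
Using \eqref{br1}, \eqref{br2}, and $[Q]\to c\|R\|_{L^2}^2$, we conclude that
$$
(\Xi,Q_1)=b^3\bigl(c\|yR\|_{L^2}^2+o(1)\bigr)\quad\text{and}\quad(\Xi,iQ_2)=-2b\bigl(c\|R\|_{L^2}^2+o(1)\bigr).
$$
This proves the proposition.
\end{proof}

\section{The linearized flow}\label{S:lin}

From now on $p$ is fixed so that Theorem~\ref{T:Li} applies and $\kappa>0$. The linearization of \eqref{Phieq} is
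$$
\cA:=\cM-\cD,\qquad\cM:=i\Delta_y+V,\qquad V:=iF'(\Phi).
$$
By Lemma~\ref{L:Phi} and \eqref{param}, $|\nabla^jV|\lesssim\jp Y^{-2-j}$ and $|V|\leq(m-3)b$.

The functions $iU$, $\partial_{x_j}U$, and $\partial_tU$ are homogeneous solutions of the linearization of \eqref{NLS}. Evaluating them at $t=-\frac{1+Z^2}{2b}$, we find
$$
\cA(i\Phi)=0,\qquad\cA\,\partial_{y_j}\Phi=b\,\partial_{y_j}\Phi,\qquad\cA\,\cD\Phi=2b\,\cD\Phi .
$$
Since $\cA Z=Z(\cA-b)$, the functions
$$
Z\partial_{y_j}\Phi,\qquad Z\cD\Phi=-b\,\partial_Z\Phi,\qquad Z^2\cD\Phi=-bZ\partial_Z\Phi
$$
are also eigenfunctions, with eigenvalues $0$, $b$, and $0$. All these $2d+4$ functions lie in $\cH$. They are linearly independent, as one sees from their eigenvalues and their leading Taylor coefficients at $Z=0$. Let $\cE$ denote their span.

For $a=(a_1,\dots,a_5)\in\R\times\R\times\R\times\R^n\times\R^d$, define
$$
\Gamma_a:=ia_1+a_2\Lambda+a_3Z\partial_Z+a_4\cdot\nabla+Za_5\cdot\nabla_y .
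$$
Then $a\mapsto\Gamma_a\Phi$ is an isomorphism from $\R^{2d+4}$ onto $\cE$.

\begin{proposition}[Decay modulo $\cE$]\label{P:decay}
The operator $\cA$ generates a strongly continuous semigroup on $\cH$. There exist $\nu>0$ and a bounded projection $\Pi$ onto $\cE$, commuting with the semigroup, such that
$$
\|e^{s\cA}(1-\Pi)\|_{\cH\to\cH}\lesssim e^{-\nu s}\quad\text{for }s\geq0 .
$$
\end{proposition}

\begin{proof}
The flow of $i\Delta_y-\cD$ consists of a free Schr\"odinger evolution in $y$, a phase rotation, and a dilation. It multiplies the $\dot H^r$ norm by $e^{-b(r+\alpha-n/2)s}$. By Hardy's inequality and Rellich's theorem, multiplication by $\jp Y^{-2}$ is compact from $\cH$ to $H^{m-1}$. In particular $V$ is bounded on $\cH$, so $\cA$ is a generator. Moreover,
\begin{align*}
(\cA\psi,\psi)_\cH&\leq-b\delta\|\psi\|_{\dot H^\sigma}^2-\bigl(b(m-1)-\|V\|_{L^\infty}\bigr)\|\psi\|_{\dot H^m}^2+C\|\jp Y^{-2}\psi\|_{H^{m-1}}\|\psi\|_\cH\\
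&\leq-\tfrac{b\delta}2\|\psi\|_\cH^2+C\|\jp Y^{-2}\psi\|_{H^{m-1}}^2 .
\end{align*}
Thus $\cA$ is a compact perturbation of the generator of an exponentially decaying semigroup. By the theory of quasi-compact semigroups \cite[\S V.3]{EN}, its spectrum in the closed right half-plane consists of finitely many eigenvalues of finite algebraic multiplicity. If $\Pi$ is the associated Riesz projection, the semigroup decays exponentially on $\ker\Pi$. The range $\cE_0$ of $\Pi$ contains $\cE$, so it remains to prove $\dim\cE_0\leq2d+4$.

For $0\leq j\leq m-2$, the trace $\tau_j\psi:=\partial_Z^j\psi|_{Z=0}$ maps $\cH$ into $\dot H^{\sigma-1/2}(\R^d)=\dot H^{s_c+\delta}(\R^d)$. Define inductively $\cE_{j+1}:=\cE_j\cap\ker\tau_j$. By the Leibniz rule,
$$
\tau_j\cA\psi=(\cL-jb)\tau_j\psi\quad\text{for }\psi\in\cE_j .
$$
Hence each $\cE_j$ is invariant under $\cA$. Also, $\tau_j\cE_j$ is a finite-dimensional $\cL$-invariant space on which all eigenvalues of $\cL$ have real part at least $jb$. By Theorem~\ref{T:Li}, $\dim\cE_j/\cE_{j+1}$ is at most $d+2$, $d+1$, and $1$ for $j=0$, $1$, and $2$, respectively, and is zero for $j\geq3$. Therefore
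$$
\dim\cE_0\leq2d+4+\dim\cE_{m-1}.
$$

For $\psi\in\cE_{m-1}$, Hardy's inequality in $Z$ gives $\|Z^{1-m}\psi\|_{L^2}\lesssim\|\partial_Z^{m-1}\psi\|_{L^2}<\infty$. On $\{Z\neq0\}$ we have
$$
\cA(Z^{1-m}\psi)=Z^{1-m}\bigl(\cA+(m-1)b\bigr)\psi .
$$
On $L^2(\R^n)$, the operator $\cA$ is the sum of a skew-adjoint operator and the bounded operator $b(\frac n2-\alpha)+V$, whose norm is at most $(m-2)b$. The Schwartz functions vanishing near $\{Z=0\}$ form a core, as they are dense and invariant under the free flow. So if $\cE_{m-1}\neq\{0\}$, then $\cA$ has an $L^2$ eigenvalue with real part at least $(m-1)b$. This is impossible.
\end{proof}

The next lemma is the source of the law \eqref{law}.

\begin{lemma}\label{L:proj}
There are $c_1,c_2\in\R$ such that
$$
\Pi(i\partial_Z^2\Phi)=c_1\,i\Phi+c_2\,\Lambda\Phi+\kappa\,Z\partial_Z\Phi .
$$
\end{lemma}

\begin{proof}
The projection $\Pi$ commutes with the reflections $y\mapsto-y$ and $Z\mapsto-Z$. Hence the formula holds with some real number $\kappa'$ in place of $\kappa$. To identify it, consider the bounded operator
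$$
J:\cH\to L^2(\R^d),\qquad J\psi:=(b\,\partial_Z^2\psi+\cM\psi)\big|_{Z=0}.
$$

We claim that $J\cA=(\cL-2b)J$ on the domain of $\cA$. Let $\dot V$ be the value of $\partial_t[iF'(U)]$ at $t=-\frac1{2b}$. At $Z=0$ we have $\partial_ZV=0$ and $b\,\partial_Z^2V=-\dot V$. Hence
$$
b\,\partial_Z^2\cA\psi=(\cL-2b)\,b\,\partial_Z^2\psi-\dot V\psi\quad\text{at }Z=0 .
$$
On the same slice, \eqref{U} gives $\dot V=2bV+[\cD,V]$, while $[\cD,i\Delta]=-2b\,i\Delta$. Therefore $\cM\cL=(\cL-2b)\cM+\dot V$ there. Adding the two identities proves the claim.

By \eqref{Xi}, the functional $\psi\mapsto(\Xi,J\psi)$ is consequently invariant under $e^{s\cA}$. So it vanishes on $\ker\Pi$ and on the growing mode $\cD\Phi$. Using the expansion
$$
\Phi=Q-\tfrac{Z^2}{2b}Q_1+\tfrac{Z^4}{8b^2}Q_2+O(Z^6)
$$
and the identities $\cM(iQ)=iQ_1$ and $\cM(iQ_1)=iQ_2+(\cL-2b)(iQ_1)$, we compute
$$
J(i\Phi)=0,\qquad J(Z\partial_Z\Phi)=-2Q_1,\qquad J(i\partial_Z^2\Phi)=\tfrac2b\,iQ_2-\tfrac1b(\cL-2b)(iQ_1).
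$$
In particular, the functional also vanishes on $\Lambda\Phi=\frac1b(\cD\Phi-i\Phi)$. Applying it to $i\partial_Z^2\Phi$ gives $\frac2b(\Xi,iQ_2)=-2\kappa'(\Xi,Q_1)$. By \eqref{kdef}, $\kappa'=\kappa$.
\end{proof}

\section{Construction of the blowup solutions}\label{S:proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
There are six steps. The first introduces the data and the moving frame, and the second sets up a bootstrap. Steps 3 to 5 close it, and Step 6 returns to the original variables. Throughout, $h_0>0$ is sufficiently small, and implicit constants do not depend on it.

\textbf{Step 1:} The data and the frame.

We take
$$
\rho(s):=h_0^{8/\delta}e^{-bs},\quad\text{so that}\quad(\partial_s+bY\cdot\nabla)\chi=0 .
$$
Let $\mathcal O$ consist of the functions $u_0(x,z)=v_0(x,h_0z)$ with $v_0\in S^{M,k}$ and
\begin{equation}\label{data}
\|v_0-\chi\Phi\|_{\rho(0)}<h_0^4,\qquad\sup_Y\frac{|v_0-\chi\Phi|}{|\chi\Phi|}<\frac14,
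\end{equation}
where $\chi$ is evaluated at $s=0$. The smooth function $\chi\Phi$ belongs to $S^{M,k}$, and its modulus is bounded below by a positive multiple of $\jp Y^{-M}$. Hence $\mathcal O$ is open and contains $C^\infty$ functions.

Fix $u_0\in\mathcal O$, and let $u$ be the solution obtained by iterating Proposition~\ref{P:lwp}. Write $D_hY:=(y,Z/h)$. Given parameters $t$, $\gamma\in\R$, $\lambda,h>0$, $X_0\in\R^n$, and $g\in SO(d,1)$, set
$$
v(Y):=\lambda^\alpha e^{-i\gamma}u(t,X_0+\lambda gD_hY),\qquad\zeta:=v-\Phi,\qquad\eps:=v-\chi\Phi .
$$
Define $a\in\R^{2d+4}$ by
\begin{equation}\label{feedback}
\Gamma_a\Phi=(\cA+1)\Pi\zeta-h^2\,\Pi(i\partial_Z^2\Phi).
\end{equation}
By \eqref{weak}, $a$ is a continuous function of the parameters. We let these evolve as a maximal solution of
\begin{equation}\label{ode}
\begin{gathered}
t_s=\lambda^2,\qquad\gamma_s=1+a_1,\qquad\lambda_s=-(b+a_2)\lambda,\qquad h_s=a_3h,\\
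(X_0)_s=-\lambda gD_ha_4,\qquad g_s=-h\,gB(a_5),
\end{gathered}
\end{equation}
starting from $(t,\gamma,\lambda,h,X_0,g)=(0,0,1,h_0,0,I)$. Here $B(\theta)(x,z):=(z\theta,\theta\cdot x)$ is the generator of a Lorentz boost.

By the symmetries of \eqref{HNLS} and the chain rule,
\begin{equation}\label{veq}
\cT v=iF(v),\qquad\cT:=\partial_s-i(\Delta_y-h^2\partial_Z^2)+\cD+\Gamma_a+h^2(a_5\cdot y)\partial_Z .
\end{equation}

\textbf{Step 2:} The bootstrap hypotheses.

Let $c_0:=\frac14\inf\jp Y^\alpha|\Phi|$ and $\Upsilon:=\jp Y^{\alpha+\delta}\chi^{-1}|v|$. Assume that on an interval $[0,s_1]$,
\begin{equation}\label{boot}
h\leq2h_0,\qquad\|\Pi\zeta\|_\cH\leq h^3,\qquad\|\eps\|_\rho\leq h^{7/4},\qquad\inf_Y\Upsilon\geq c_0 .
\end{equation}
At $s=0$, \eqref{data} gives $\|\zeta\|_\cH+\|\eps\|_\rho\lesssim h_0^4$ and $\Upsilon\geq3c_0$. All four quantities in \eqref{boot} are continuous in $s$, by Proposition~\ref{P:lwp}. We will improve each bound.

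Under \eqref{boot} we have $\|v\|_\rho\lesssim1$, so $v$ is admissible by \eqref{ptwise}. By \eqref{feedback} and Lemma~\ref{L:proj},
\begin{equation}\label{abound}
|a|\lesssim h^2\quad\text{and}\quad|a_3+\kappa h^2|+|a_4|+|a_5|\lesssim h^3 .
\end{equation}
This proves \eqref{law}. As $\kappa>0$, the function $h$ is decreasing, which improves the first hypothesis. Since also $|h_s/h|\lesssim h_0^2$, for each fixed $\nu'>0$ and small $h_0$ we have
\begin{equation}\label{slow}
e^{-\nu's}h_0^r+\int_0^se^{-\nu'(s-s')}h(s')^r\,ds'\lesssim h(s)^r\qquad(0\leq r\leq4).
\end{equation}
In particular, $\rho\leq\rho^{\delta/2}\lesssim h^4$.

\textbf{Step 3:} The estimate in $\cH$.

By \eqref{Phieq} and \eqref{veq},
$$
\zeta_s=\cA\zeta-ih^2\partial_Z^2\Phi-\Gamma_a\Phi+\cR,
$$
where
$$
\cR:=-ih^2\partial_Z^2\zeta-\Gamma_a\zeta-h^2(a_5\cdot y)\partial_Zv+i\bigl[F(v)-F(\Phi)-F'(\Phi)\zeta\bigr].
$$
By \eqref{weak}, every term here is continuous in $s$ with values in $\cH$.

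Since $\zeta=\eps-(1-\chi)\Phi$, we have $\|\zeta\|_0\lesssim h^{7/4}$. By \eqref{weak} and \eqref{abound}, the first three terms of $\cR$ are $O(h^{15/4})$ in $\cH$. The bracket equals
\begin{align*}
\bigl[F(v)-F(\chi\Phi)-F'(\chi\Phi)\eps\bigr]&+(\chi^p-1)F(\Phi)\\
&+(\chi^{p-1}-1)F'(\Phi)\eps+(1-\chi)F'(\Phi)\Phi .
\end{align*}
By \eqref{quad}, \eqref{symbol}, and \eqref{chi}, its $\|\cdot\|_0$ norm is $O(h^{7/2}+\rho^{\delta/2})$. Therefore $\|\cR\|_\cH\lesssim h^{7/2}$.

The choice \eqref{feedback} gives
\begin{align*}
\partial_s\Pi\zeta&=-\Pi\zeta+\Pi\cR,\\
\partial_s(1-\Pi)\zeta&=\cA(1-\Pi)\zeta+(1-\Pi)(\cR-ih^2\partial_Z^2\Phi).
\end{align*}
Duhamel's formula, Proposition~\ref{P:decay}, and \eqref{slow} now yield
\begin{equation}\label{zeta}
\|\Pi\zeta\|_\cH\lesssim h^{7/2}\quad\text{and}\quad\|\zeta\|_\cH\lesssim h^2 .
\end{equation}
This improves the second hypothesis.

\textbf{Step 4:} The weighted energy estimate.

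Since $\chi$ is transported by $bY\cdot\nabla$, equation \eqref{Phieq} gives
\begin{align*}
\cT(\chi\Phi)-iF(\chi\Phi)={}&-i[\Delta_y,\chi]\Phi+i(\chi-\chi^p)F(\Phi)\\
&+\bigl(ih^2\partial_Z^2+\Gamma_a+h^2(a_5\cdot y)\partial_Z\bigr)(\chi\Phi).
\end{align*}
By \eqref{symbol} and \eqref{chi}, this is $O(\rho+h^2)$ in the norm $\|\cdot\|_\rho$. Together with \eqref{quad}, we obtain
\begin{equation}\label{epseq}
\cT\eps=\chi^{p-1}V\eps+f,\qquad\|f\|_\rho\lesssim h^2 .
\end{equation}

We apply $\nabla^j$ to \eqref{epseq} and pair with $w_j^2\nabla^j\eps$. This is justified by approximating the data and the right-hand side in $\Sigma$ by Schwartz functions, since $\cT$ is the free Schr\"odinger operator in other coordinates. Put
$$
\eta:=\|\eps\|_\rho\quad\text{and}\quad\eta':=\sum_{j<k}\|\jp Y^{-\frac12}w_j\nabla^j\eps\|_{L^2}.
$$
We list the contributions to $\frac12\partial_s\eta^2$.

The operator $\cD$ and the time dependence of the weights contribute
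$$
\sum_j\int\Bigl[(\partial_s+bY\cdot\nabla)\log w_j-b\bigl(j+\alpha-\tfrac n2\bigr)\Bigr]w_j^2|\nabla^j\eps|^2\,dY .
$$
We have $(\partial_s+bY\cdot\nabla)\log w_j\leq b(j-\sigma)+b\jp Y^{-2}$. So for $j<k$ the bracket is at most $-b\delta+b\jp Y^{-2}$. For $j=k$ it is at most $-b(k-1)$.

The second-order part of $\cT$ contributes nothing when $j=k$, because $w_k=1$. For $j<k$, integration by parts and \eqref{weights} bound its contribution by
$$
C\int w_j|\nabla w_j|\,|\nabla^j\eps|\,|\nabla^{j+1}\eps|\,dY\lesssim\eta'\eta .
$$

The rest of $\cT$ consists of a constant and a real affine vector field, with coefficients of size $O(h^2)$. It contributes $O(h^2\eta^2)$, again by \eqref{weights}.

The potential contributes at most $(m-3)b\|\nabla^k\eps\|_{L^2}^2$ when $j=k$ and all derivatives fall on $\eps$. Its remaining terms are $O(\eta'\eta)$.

As $k>m$, summing these contributions gives
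$$
\tfrac12\partial_s\eta^2\leq-(b\delta-Ch^2)\eta^2+C\eta(\eta'+h^2).
$$
To estimate $\eta'$, we split $\R^n$ at a large radius $r_0$. The exterior contributes $O(r_0^{-1/2}\eta)$. In the interior the weights are comparable to $1$, uniformly in $\rho$, and we interpolate between $L^2$ and $H^k$. Thus, for every $\theta>0$,
$$
\eta'\leq\theta\eta+C_\theta\|\eps\|_{L^\infty}.
$$
By \eqref{zeta}, $\|\eps\|_{L^\infty}\lesssim\|\zeta\|_\cH+\rho^{\delta/2}\lesssim h^2$. Fixing $\theta$ small, we arrive at $\partial_s\eta^2\leq-b\delta\eta^2+Ch^4$. By \eqref{data} and \eqref{slow},
$$
\|\eps\|_\rho\lesssim h^2,
$$
which improves the third hypothesis.

\textbf{Step 5:} The solution does not vanish.

The first-order part of $\cT$ is $\partial_s+\xi\cdot\nabla$, where $\xi=bY+O(h^2\jp Y)$ is real and affine. The nonlinearity in \eqref{veq} does not change the modulus of $v$, so
$$
(\partial_s+\xi\cdot\nabla)|v|\geq-(b+a_2)\alpha|v|-C|\nabla^2v| .
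$$
Using \eqref{ptwise} for $\nabla^2v$, we find
$$
(\partial_s+\xi\cdot\nabla)\Upsilon\geq\bigl(b\delta-Ch^2-C\jp Y^{-2}\bigr)\Upsilon-C\jp Y^{2\delta-2}.
$$
Since $\Upsilon\geq c_0$, there is a radius $r_1$, independent of $h_0$, such that the right side is non-negative for $|Y|\geq r_1$. For $|Y|\leq r_1$, Step~4 gives $\Upsilon\geq4c_0-C_{r_1}h^2\geq3c_0$.

From any point with $|Y|>r_1$, follow the integral curve of $\xi$ backward until it reaches $s=0$ or $|Y|=r_1$. This shows that $\Upsilon\geq3c_0$ everywhere, which improves the last hypothesis.

Consequently, \eqref{boot} holds for as long as the solution of \eqref{ode} exists. On a bounded interval of $s$, \eqref{abound} keeps $(\gamma,\lambda,h,X_0,g)$ in a compact set. Then \eqref{boot} shows that $u(t(s))$ satisfies the hypotheses of Proposition~\ref{P:lwp} with a uniform $A$. So the solution of \eqref{ode} exists, and all the estimates above hold, for every $s\geq0$.

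\textbf{Step 6:} Asymptotics.

By \eqref{law}, $2\kappa sh^2\to1$ as $s\to\infty$. Hence $a\to0$ and $\lambda_s/\lambda\to-b$, so that
$$
T:=\int_0^\infty\lambda^2\,ds<\infty .
$$
Since $\partial_t\lambda^2\to-2b$ and $|\log(T-t)|=(2b+o(1))s$, we get
$$
\lambda/\lambda_*\to1\quad\text{and}\quad\lambda/(h\mu_*)\to1 .
$$

By \eqref{abound}, $|g^{-1}g_s|\lesssim h^4$, and $\int_s^\infty h^4\,ds'\lesssim h(s)^2$ by \eqref{law}. Thus $g$ has a limit $g_*$, with $|g-g_*|\lesssim h^2$. Likewise $|(X_0)_s|\lesssim\lambda h^2$, so $X_0$ has a limit $X_*$, with $|X_0-X_*|\lesssim\lambda h^2$.

It follows that the left side of \eqref{conv} equals $(1+o(1))\,v(s,A_sY+Y_s)$, where the matrices $A_s$ tend to $I$ and the vectors $Y_s$ tend to $0$. By \eqref{zeta}, $v\to\Phi$ in $\cH\subset L^\infty\cap\dot H^1$. Together with Lemma~\ref{L:Phi}, this proves \eqref{conv}. In particular, $u$ blows up at time $T$. The same convergence gives
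$$
\|\nabla u\|_{L^2}^2\sim\lambda^{2s_c-1}h^{-1}\bigl(\|\nabla_yv\|_{L^2}^2+h^2\|\partial_Zv\|_{L^2}^2\bigr)\sim\lambda^{2s_c-1}h^{-1},
$$
which is \eqref{rate}.

Finally, let $|X-X_*|\geq r>0$ and let $t$ be close to $T$. The corresponding point $Y$ satisfies $|Y|\gtrsim rh/\lambda$. By \eqref{HNLS} and \eqref{ptwise},
$$
\bigl|\partial_t|u|\bigr|\lesssim\lambda^{-\alpha-2}\jp Y^{\delta-\alpha-2}\lesssim_r\lambda^{-\delta}h^{-\alpha-2}.
$$
The right side is integrable in $t$ up to $T$. Hence $u$ stays bounded on $\{|X-X_*|\geq r\}$, and the proof is complete.
\end{proof}

\end{document}
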